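\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fa}{\mathfrak{a}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\cris}{\mathrm{cr}}\newcommand{\HT}{\mathrm{HT}}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\str}{str}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\rad}{rad}
\newtheorem{mainthm}{Theorem}\renewcommand{\themainthm}{\Alph{mainthm}}
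\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}

\title[Adjoint Selmer groups]{Adjoint Selmer groups of regular polarized Galois representations with arbitrary image}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be odd, and let $\rho$ be a semisimple, geometric, regular, totally odd polarized $p$-adic Galois representation of a CM field. We show that the geometric Bloch--Kato Selmer group of its adjoint representation vanishes if and only if the irreducible constituents of $\rho$ all have the same weight. Nothing is assumed about the image of $\rho$, and $\rho$ is not assumed to be automorphic. The proof uses Selmer classes to place a reducible representation in a generically irreducible Taylor--Wiles family, and then compares automorphic multiplicities at two points of that family.
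\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Fix an odd prime $p$, a sufficiently large finite extension $E/\Q_p$, and a CM field $F$ with maximal totally real subfield $F^+$ and complex conjugation $c\in G_{F^+}$. Let $S$ be a finite set of finite places of $F^+$ that includes the $p$-adic ones, and write $F(S)$ for the largest extension of $F$ unramified outside $S$. For a de Rham representation $W$ of $\Gal(F(S)/F^+)$, put
\[ H^1_g(F(S)/F^+,W)=\ker\Big(H^1(F(S)/F^+,W)\to\prod_{v|p}H^1(F_v^+,B_{\dR}\otimes_{\Q_p}W)\Big). \]
According to the conjectures of Bloch and Kato \cite{BK}, this group is zero when $W$ is pure of weight zero. We study the case of an adjoint representation.

Let $\rho:\Gal(F(S)/F)\to\GL_n(E)$ be continuous and semisimple. Call it \emph{polarized} if it comes with a totally odd character $\mu$ of $G_{F^+}$ and a perfect symmetric pairing with $\langle\rho(g)a,\rho(cgc)b\rangle=\mu(g)\langle a,b\rangle$. Then $\ad(\rho)=\mathfrak{gl}_n(E)$ becomes a $G_{F^+}$-module, with $c$ sending a matrix to minus its adjoint. Call $\rho$ \emph{regular} if it is de Rham above $p$, with $n$ distinct Hodge--Tate weights at each embedding. In that case the determinant of a constituent $\sigma$ comes from an algebraic Hecke character. We define the \emph{weight} of $\sigma$ to be the weight of that character divided by $\dim\sigma$.

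\begin{mainthm}\label{A}
Let $\rho$ be semisimple, polarized and regular. Then
\[ H^1_g(F(S)/F^+,\ad(\rho))=0 \]
if and only if all irreducible constituents of $\rho$ have the same weight. When they do,
\begin{enumerate}
\item every constituent $\sigma$ satisfies $\sigma^c\cong\sigma^\vee\otimes\mu$;
\item $H^2(F(S)/F^+,\ad(\rho))=0$;
\item $H^1(F(S)/F^+,\ad(\rho))$ maps isomorphically onto $\prod_{v|p}H^1(F^+_v,\ad(\rho))/H^1_g(F_v^+,\ad(\rho))$.
\end{enumerate}
In particular, all of this holds if $\rho$ is absolutely irreducible, and it holds if $\rho=\rho_{\Pi,\iota}$ for any regular algebraic polarizable cuspidal automorphic representation $\Pi$ of $\GL_n(\mathbb A_F)$.
\end{mainthm}

Allen \cite[Theorem A]{All} proved the vanishing, together with (2) and (3), for absolutely irreducible $\rho$ under two hypotheses: (a) $\rho$ becomes automorphic over a CM field $L$; (b) $\zeta_p\notin L$ and $\overline\rho(G_{L(\zeta_p)})$ is adequate. See also \cite{BHS}. For automorphic $\rho$, Newton and Thorne \cite{NT} replaced (b) by the condition that $\rho(G_{F(\zeta_{p^\infty})})$ is enormous. Thorne \cite{Tho} then required only that $\rho|_{G_{F(\zeta_{p^\infty})}}$ be irreducible, and suggested that this is the limit of the method. A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW} have extended \cite{NT} to automorphic representations that need not be polarizable, again with enormous image. Theorem~\ref{A} removes (b) altogether, and of (a) it keeps only regularity. It covers reducible representations and those induced from a subfield of $F(\zeta_{p^\infty})$, for which Taylor--Wiles primes do not detect all dual Selmer classes.

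As in \cite{All}, there are consequences for totally real fields and for deformation rings.

\begin{mainthm}\label{B}
Let $\rho$ be an absolutely irreducible regular representation of $\Gal(F^+(S)/F^+)$, valued in $\mathrm{GO}_n(E)$ with totally even multiplier or in $\mathrm{GSp}_n(E)$ with totally odd multiplier. Let $W$ be $\mathfrak{so}_n$ or $\mathfrak{sp}_n$ accordingly. Then $H^1_g(F^+(S)/F^+,W)=0$, and the analogues of (2) and (3) hold for $W$.
\end{mainthm}

\begin{mainthm}\label{C}
Let $R_{\mathcal S}$ be the universal polarized deformation ring of \cite[Theorem C]{All}, attached to an absolutely irreducible $n$-dimensional residual representation and a totally odd de Rham multiplier. Then $R_{\mathcal S}[1/p]$ is formally smooth of dimension $\frac{n(n+1)}2[F^+:\Q]$ at every closed point whose representation is regular.
\end{mainthm}

Here is the idea when $\rho=\rho_1\oplus\rho_2$. An off-diagonal Selmer class gives a homomorphism into the special fibre of an order in $\mathrm M_n(E[[x]])$. The image of this homomorphism spans the special fibre, although $\rho$ is reducible, and that is enough for Taylor--Wiles primes to control deformations with values in the order. After tensoring with an auxiliary representation, we can therefore join $\rho$ to an irreducible cuspidal point $\rho'$ by a family over an integral domain. A trace identity shows that the multiplicity of $\rho$ in the cohomology of a unitary group is at least that of $\rho'$. But an endoscopic parameter has smaller multiplicity than a stable one. Constituents that are not polarized are excluded by the same construction, with Selmer classes supplied by an Euler characteristic computation.

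Several ideas are borrowed. Deformation theory with bounded denominators comes from \cite{FKP}, \cite{NT} and \cite{Tho}, and our Taylor--Wiles level structure is that of \cite{Tho}. In dimension two, Thorne \cite{ThoFM} transfers modularity between representations that are $p$-adically close. The use of matrix orders at reducible points follows Ribet and \cite{BC}, and the non-abelian local conditions are Kim's \cite{Kim}. Exchanging local components between tensor factors is Harris's trick, as developed in \cite{BLGGT} and \cite{CEG}. The local Theorem~\ref{link}, which takes the place of the potential diagonalizability hypothesis of \cite{BLGGT}, combines Colmez's density theorem \cite{Col} with the factorization of spaces of flags from \cite{FM}.

We do not treat $p=2$, which \cite{NT} and \cite{Tho} allow, or irregular weights. We use the endoscopic classification for unitary groups in the form stated in \ref{endo}, and so depend, as that classification does, on the stabilization of the twisted trace formula and its weighted fundamental lemma.

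\subsection*{Outline} In \S\ref{def} we construct local and global families of Galois representations; no automorphic forms appear there. In \S\ref{aut} we construct the auxiliary tensor factors and compare multiplicities. The theorems above are proved in \S\ref{mainsec}.

\section*{Notation and conventions}

The field $E$ has integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We enlarge it freely, so irreducible means absolutely irreducible. \emph{Strongly irreducible} means irreducible on every open subgroup. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. Global representations are unramified almost everywhere, and $\overline\rho$ is the semisimplified reduction. A matrix is \emph{regular} if its eigenvalues are distinct. We put $H=G_{F(\zeta_{p^\infty})}$. For a representation $\sigma$ of $G_F$ we put $\sigma^*=(\sigma^c)^\vee$.

Twisting (\cite[Lemma 4.1.4]{CHT}), we reduce to polarized representations with $\mu|_{G_F}=1$, which we call \emph{conjugate self-dual}. These extend to homomorphisms $G_{F^+}\to\GL_n\rtimes\{1,\jmath\}$, where $\jmath$ acts by inverse adjoint. Such a representation is \emph{balanced} if it is semisimple and regular and its constituents have weight zero. Fix a de Rham character $\eta$ with $\eta\eta^c=\epsilon$. We say $\rho$ is \emph{cuspidal} if $\rho\cong\rho_{\Pi,\iota}\otimes\eta^{n-1}$ with $\Pi$ regular algebraic, conjugate self-dual and cuspidal. We say it is \emph{compatible} if it lies in a weakly compatible system of conjugate self-dual representations, pure of weight zero. Cuspidal representations are compatible and balanced, satisfy local-global compatibility, and have pure Weil--Deligne representations at all finite places (\cite[Theorem 2.1.1]{BLGGT}, \cite{Car}).

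A \emph{harmless base change} replaces $F^+$ by a finite totally real extension, and $F$ by the compositum, in such a way that $\epsilon$ and the finitely many representations under discussion keep their joint image. A compact $p$-adic Lie group has open Frattini subgroup, so linear disjointness from one finite extension ensures this. There are harmless solvable base changes with arbitrarily large completions at any finite set of finite places \cite[Lemma 4.1.2]{CHT}. Restriction to a finite extension is injective on cohomology with $E$-coefficients.

\section{Deformation theory}\label{def}

\subsection{Weil--Deligne representations and types}

Let $K/\Q_\ell$ be finite and $a:G_K\to\GL_n(E)$ continuous, and de Rham if $\ell=p$. If $\ell\ne p$, the \emph{type} of $a$ is the Jordan type of its monodromy operator $N$. If $\ell=p$, the Weil--Deligne representation is graded by the slopes $v(\alpha)/v(q)$ of the eigenvalues $\alpha$ of geometric Frobenius, and $N$ has degree $-1$. It is thus a sum of graded Jordan blocks. The \emph{type} of $a$ consists of the sizes and mean slopes of these blocks, together with the labelled Hodge--Tate weights. Types are unchanged on passing to open subgroups, and the type of a tensor product is determined by those of the factors.

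\begin{lem}\label{slopes}
Let $\ell=p$, and list the mean slopes as $s_1,\dots,s_n$, each repeated according to the size of its block. If $[K':K]$ is sufficiently divisible, the sets $\HT_\tau(a)=\{h_{\tau,1},\dots,h_{\tau,n}\}$, for $\tau:K'\to\overline\Q_p$, can be ordered so that the mean of $h_{\tau,j}$ over $\tau$ is $s_j$.
\end{lem}

\begin{proof}
The vector $(s_j)$ is majorized by the vector of slopes. By weak admissibility the latter is majorized by the mean $\overline h$ of the increasingly ordered Hodge--Tate vectors. So $(s_j)$ is a rational convex combination of permutations of $\overline h$. Distribute these permutations, in the same proportions, among the extensions to $K'$ of each embedding of $K$.
\end{proof}

\subsubsection{}\label{linked}
A \emph{family} is a continuous homomorphism $G_{K'}\to\GL_n(\cO(Z))$, with $K'/K$ finite and $Z$ a geometrically integral affinoid. If $\ell=p$, its specializations must be semistable with fixed Hodge--Tate weights. Two representations are \emph{linked} if their restrictions to an open subgroup are specializations of one family. As $\GL_n$ is connected, this depends only on their isomorphism classes.

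Let $\mathfrak X_{K'}$ be the rigid generic fibre of the lifting ring of the trivial residual representation of $G_{K'}$, or of its semistable quotient of the given weights if $\ell=p$. Two representations are linked exactly when they lie on a common geometric irreducible component of $\mathfrak X_{K'}$ for large $K'$. Suppose the Weil--Deligne representation of $b$ is generic over every finite extension, for example because it is pure. Then $b$ is a smooth point \cite[1.2.2, 1.2.7]{All}, so any two representations linked to $b$ are linked to each other.

\subsection{Local Galois deformations}

\begin{thm}\label{link}
Two representations $a,b$ of $G_K$ of the same type are linked.
\end{thm}

If $\ell\ne p$, restrict and conjugate so that $a$ and $b$ are trivial modulo $p$ and unipotently ramified with the same $N$. The relation between Frobenius and $N$ is linear in Frobenius, so we may interpolate Frobenius linearly. From now on let $\ell=p$.

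\subsubsection{}
Twist so that the Hodge--Tate weights lie in $[-k,0]$, with $k\geq1$. The type determines a graded $E$-vector space $D_0$ with an operator $N$, and we let $\varphi$ act as $p^s$ in slope $s$. After enlarging $K$ and $E$, the $(\varphi,N)$-module of $a$ is the twist of $K_0\otimes D_0$ by an unramified homomorphism $u_a:G_K\to\mathrm{Aut}(D_0)$, since the two linearized Frobenii differ by an automorphism with unit eigenvalues. The same holds for $b$. Now fix $E$, and enlarge $K$ to contain its conjugates.

Let $X$ be the Fargues--Fontaine curve for $E$ and $\mathbb C_p^\flat$. We use the following facts from \cite{FF}. Its line bundles are the $\cO(d)$, and closed points have degree one. The residue field $C_P$ at a closed point $P$ is an untilt of $\mathbb C_p^\flat$, so it has the same value group and residue field as $\overline E$. We have $H^0(\cO)=E$. For $d\geq0$, the bundle $\cO(d)$ is globally generated and has no $H^1$, and $H^0(\cO(d))$ is a Banach space. The module $D_0$ defines a $G_K$-equivariant bundle
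\[ \cE=\cM_1\oplus\dots\oplus\cM_n,\qquad 0\le\deg\cM_1\le\dots\le\deg\cM_n, \]
with the $\cM_i$ line bundles. Twisting by $u_a$ changes only the Galois action. A filtration defines a modification of $\cE$ along $\infty=\sum_{\tau:E\to K}\infty_\tau$. The filtration is admissible exactly when this modification is a trivial bundle, and then its global sections form the associated semistable representation.

Let $0\le a_{\tau,1}\le\dots\le a_{\tau,n}$ be the negatives of the filtration jumps at $\tau$. Put $Z_i=\sum_\tau a_{\tau,i}\infty_\tau$ and $d_i=\deg Z_i$.

A \emph{segment} is the affinoid algebra $A$ of the closed unit disc over $E$, with coordinate $s$, minus finitely many open discs that miss $0$ and $1$. Put $X_A=\mathrm{Proj}\bigoplus_{d\ge0}H^0(\cO(d))\widehat\otimes A$. If $f,g\in H^0(\cO(1))$ have different zeros, the Koszul sequences of $(f^j,g^j)$ are exact on global sections in non-negative degrees, and $\widehat\otimes A$ preserves this. It follows that $X_A=D_+(f)\cup D_+(g)$ maps to $X$, and that
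\[ H^0(X_A,\cO(d))=H^0(\cO(d))\widehat\otimes A,\qquad H^1(X_A,\cO(d))=0\qquad(d\ge0). \]
In the same way, an effective divisor $Z\subset X$ pulls back to the Cartier divisor $\mathrm{Spec}\,H^0(\cO_Z)\widehat\otimes A$.

\begin{lem}\label{pencil}
If $\alpha\in C_P^\times$, then $1-s+s\alpha$ is a unit in $C_P\widehat\otimes A$ for a small enough segment $A$. If $v_0,v_1$ are nowhere vanishing sections of a vector bundle on $X$, then $(1-s)v_0+sv_1$ is nowhere vanishing on $X_A$ for a small enough segment $A$.
\end{lem}

\begin{proof}
For the first claim we must invert $s-\beta$ with $\beta\in C_P\smallsetminus\{0,1\}$. Let $\delta=\min(|\beta|,|\beta-1|)$. Since $C_P$ is an immediate extension of $\overline E$, there is $\beta'\in\overline E$ with $|\beta-\beta'|<\delta$. Remove the open discs of radius $\delta$ about the conjugates of $\beta'$. For the second claim, either $v_1\in E^\times v_0$, or $v_0$ and $v_1$ are independent away from finitely many points. In both cases the first claim applies.
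\end{proof}

A \emph{frame} over $A$ is a basis $g$ of $\cE|_{k\infty}$ over $(B_{\dR}^+/t^k)\widehat\otimes_{\Q_p}A$. Taking coordinates gives a surjection $\cE\to\bigoplus_i\cO_{Z_i}$ on $X_A$, and so a map
\[ \theta_g:H^0(\cE)\widehat\otimes A\to\bigoplus_iH^0(\cO_{Z_i})\widehat\otimes A. \]
Call $g$ \emph{admissible} if $\theta_g$ is surjective with kernel free of rank $n$. This holds when the kernel sheaf is a trivial bundle. The target of $\theta_g$ is orthonormalizable, so an admissible $\theta_g$ has a continuous section. Hence admissibility is an open condition, and $\ker\theta_g$ commutes with specialization. Two objects over $E$ are \emph{joined} if they are the ends of a finite chain in which neighbours are the values at $s=0$ and $s=1$ of an object of the same kind over a segment.

\begin{prop}\label{frames}
Any two admissible frames over $E$ are joined.
\end{prop}

\begin{proof}
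By a \emph{flag} we mean a filtration $\cF_\bullet$ of $\cE$ by subbundles with $\cF_i/\cF_{i-1}\cong\cO(d_i)$.

\emph{Step 1: reduction to flags.} Every flag on $X_A$ has an adapted frame. Such a frame is admissible, because its kernel sheaf is a successive extension of the bundles $\cO(d_i)(-Z_i)\cong\cO$. Two frames adapted to one flag on $X$ differ by a triangular matrix, and are joined by linear interpolation and \ref{pencil}.

Conversely, let $g$ be admissible over $E$. Its kernel sheaf has degree zero and no $H^1$, so it is trivial. At $\infty_\tau$, lift $g$ to $B_{\dR}^+$ and write a basis of global sections as $g\,t^{a}\gamma$, where $t^a=\mathrm{diag}(t^{a_{\tau,i}})$ and $\gamma\in\GL_n(B_{\dR}^+)$. For a generic basis, each $\gamma$ is a product $\gamma^-\gamma^+$ of a lower unipotent and an upper triangular matrix. As the $a_{\tau,i}$ increase, $\beta=t^a\gamma^-t^{-a}$ is integral. Saturating the spans of the first $i$ basis vectors gives a flag to which $g\beta$ is adapted. The frames $g(1+s(\beta-1))$ all have the same kernel sheaf. So it suffices to join any two flags.

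\emph{Step 2: general position.} Let $U$ be the sheaf of lower unipotent automorphisms of $\bigoplus\cM_i$. Its graded pieces have non-negative degree, so $H^1(X_A,U)$ is trivial. At each point $P$ of $X$, a flag lies in the $U$-orbit indexed by some $w(P)\in S_n$, of codimension $\ell(w(P))$. Call the flag \emph{simple} if $w=1$ generically and $\ell(w)\le1$ everywhere. We claim that every flag is joined to a simple one.

The choices for $\cF_i$, with the other steps fixed, are given by nowhere vanishing sections of $(\cF_{i+1}/\cF_{i-1})(-d_i)$. They are all joined, by \ref{pencil}. This bundle is an extension of $\cO(d_{i+1}-d_i)$ by $\cO v_0$. Given finitely many points, it therefore has a section $v_1$ independent of $v_0$ at those points. For almost all $\lambda\in E$, the section $v_0+\lambda v_1$ vanishes nowhere, and at the given points it replaces $w$ by the shorter of $w$ and $ws_i$. At any other point it replaces $w$ by $w$ or $ws_i$. Such moves first make $w=1$ generically. Then they decrease $\sum_P\max(\ell(w(P))-1,0)$ to zero, proving the claim.

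\emph{Step 3: simple flags.} For $i<n$, let $\Delta_i$ and $\Delta_i'$ be the Pl\"ucker coordinates of $\cF_i$ for the rows $\{1,\dots,i\}$ and $\{1,\dots,i-1,i+1\}$. They are sections of line bundles that do not depend on the flag. For a simple flag, the pairs $(\Delta_i,\Delta_i')$, and $(\Delta_i,\Delta_j)$ for $i\ne j$, vanish nowhere. Given two simple flags, interpolate these sections linearly. By \ref{pencil} the same pairs vanish nowhere on some $X_A$.

The open sets $V_i=\{\Delta_j\ne0\text{ for all }j\ne i\}$ cover $X_A$, and any two meet in $V_0=\{\text{all }\Delta_j\ne0\}$. Let $\cF^{(i)}$ be the standard filtration of $\cE$, with its $i$th step modified using the line $(\Delta_i:\Delta_i')$ in $\cM_i\oplus\cM_{i+1}$. On $V_0$ it is the translate of the standard filtration by the elementary matrix $x_i\in U$ with entry $\Delta_i'/\Delta_i$. The cocycle $x_ix_j^{-1}$ splits, so there are $y_i\in U(V_i)$ with $y_ix_i$ independent of $i$. The filtrations $y_i\cF^{(i)}$ glue. The result is a flag, since by construction the determinant of its $i$th step is $\cO(d_1+\dots+d_i)$.

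On $V_i$, the first given flag also has the form $y_i^0\cF^{(i)}|_{s=0}$, with $y_i^0x_i$ independent of $i$. So it differs from the glued flag at $s=0$ by an element $\gamma\in U(X)$, and $1+s(\gamma-1)$ joins the two. The same holds at $s=1$.
\end{proof}

\begin{proof}[Proof of \ref{link}]
The representation $a$ gives a pair $(u_a,g_a)$, where $g_a$ is an admissible frame fixed by the $u_a$-twisted action. Likewise for $b$. Choose an unramified $u^*$ acting on the blocks of $D_0$ by units that are multiplicatively independent. The corresponding Weil--Deligne representation is generic over every finite extension. Enlarge $K$ so that $u_a,u_b,u^*$ are trivial modulo $p$. Interpolating Frobenius linearly and using \ref{frames}, we get a chain of pairs $(u,g)$ over segments,
\[ (u_a,g_a),\ (u^*,g_a),\ \dots,\ (u^*,g_b),\ (u_b,g_b), \]
in which all frames are admissible.

On each segment $A$ there is some frame fixed by the $u$-twisted action, because $u$ becomes trivial over $\breve\Q_p\widehat\otimes A$. Frames whose coordinates relative to this one lie in $\overline K\otimes_{\Q_p}A$ are fixed by an open subgroup. They are dense, since $\overline K$ is dense in $B_{\dR}^+/t^k$ \cite{Col}. Approximate the interior vertices of the chain by such frames. Then approximate the frame on each segment, and correct it by a small term linear in $s$ so that it has the chosen end values.

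The new frames $g$ are admissible, and $\theta_g$ is equivariant for an open subgroup. So each $\ker\theta_g$ is a family of semistable representations. The interior vertices are generic, so $a$ and $b$ are linked by \ref{linked}.
\end{proof}

\subsection{Degenerations}

Let $G_K$ act continuously on a unipotent group $U$ over $E$, with de Rham Lie algebra if $\ell=p$. A cocycle $G_K\to U(E)$ is \emph{finite} if it becomes a coboundary on inertia ($\ell\ne p$), or in $U(B_{\cris}\otimes E)$ ($\ell=p$).

\begin{lem}\label{finite}
Let $1\to Z\to U'\to U\to1$ be a central extension whose sequence of Lie algebras splits as $G_K$-modules. Every finite cocycle $\kappa$ in $U$ lifts to a finite cocycle in $U'$. If $U$ is abelian, the $Z$-coordinate of the lift can be taken to be a quadratic function of $\kappa$, compatibly with any given equivariant grading.
\end{lem}

\begin{proof}
If $\ell\ne p$, then $\kappa$ is given by a conjugating element and an inertia-invariant value at Frobenius. Lift both using the splitting.

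If $\ell=p$, write $\kappa(g)=\gamma^{-1}g(\gamma)$. Then $\varphi(\gamma)\gamma^{-1}$ is Galois invariant. Also $\gamma\in\delta\, U(B_{\dR}^+\otimes E)$ for some invariant $\delta$, by d\'evissage from \cite[Lemma 3.8.1]{BK}. Lift these two invariant elements using the splitting. The fundamental exact sequence
\[ 0\to\Q_p\to B_{\cris}\xrightarrow{(\varphi-1,\,1)}B_{\cris}\oplus B_{\dR}/B_{\dR}^+\to0 \]
lets us choose a lift $\gamma'$ of $\gamma$ having these as its invariants. It then shows that $\gamma'^{-1}g(\gamma')\in U'(E)$. When $U$ is abelian, make all choices by graded linear sections.
\end{proof}

\subsubsection{}
Let $\rho=\bigoplus\rho_i$ be balanced, with irreducible constituents $\rho_i$ acting on spaces $V_i$. These are pairwise non-isomorphic by regularity. Consider an order
\[ \Lambda=\bigoplus_{i,j}x^{m_{ij}}\Hom(V_j,V_i)[[x]],\qquad m_{ii}=0,\quad m_{ij}>0\ (i\ne j),\quad m_{ik}\le m_{ij}+m_{jk}, \]
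that is stable under the adjoint involution. Put $\Lambda_0=\Lambda/x\Lambda$, whose radical is the sum of the off-diagonal blocks. For an $\cO[x]$-algebra $A$, let $\Lambda_A$ be the $A$-algebra that is free on the symbols $x^{m_{ij}}E_{ab}$, with the same multiplication. It maps to $\mathrm M_n(A)$. Put $\cG(A)=\Lambda_A^\times\rtimes\{1,\jmath\}$.

\begin{defn}
A \emph{degeneration} of $\rho$ is a homomorphism $r:G_{F^+}\to\Lambda_0^\times\rtimes\{1,\jmath\}$ obtained by multiplying $\rho$ by a cocycle in $1+\rad\Lambda_0$ that is finite at all finite places. It is \emph{large} if $\Lambda_0$ is spanned by the $r(h)$ for $h$ in the interior of $\{h\in H: r(h)\text{ is semisimple}\}$.
\end{defn}

Semisimple elements contain a dense open subset of any reductive group in characteristic zero, connected or not. So if $\rho|_H$ is irreducible, then $\rho$ is a large degeneration of itself.

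\begin{lem}\label{cyc}
Let $r$ be a degeneration of $\rho$, and let $r'$ be the extension to $G_{F^+}$ of a balanced representation. Then $\epsilon$ has infinite image on $\ker r\cap\ker r'$. In particular $\rho(H)$ is open in $\rho(G_F)$.
\end{lem}

\begin{proof}
Otherwise the Lie algebra $\mathfrak h$ of the image of $(r,r')$ has a trivial quotient as a $G_{F^+}$-module. The trivial composition factors of $\Lambda_0\oplus\ad(r')$ are given by the forms $\tr_\sigma-\tr_{\sigma^*}$, for constituents $\sigma\not\cong\sigma^*$. These forms vanish on $\mathfrak h$, because $\det\sigma/\det\sigma^*$ has finite order in weight zero.
\end{proof}

By Sen's theorem, the identity component of the Zariski closure of $\rho(G_F)$ contains the Hodge--Tate cocharacters, so its weights on $\rho$ are distinct. By \ref{cyc} this is also the identity component for $\rho(H)$. Hence distinct constituents of $\rho$ remain disjoint on every open subgroup of $H$.

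\begin{lem}\label{arc}
Let $r$ be a degeneration of $\rho$, let $w$ be a finite place of $F$, and let $b$ be a pure representation of $G_{F_w}$ of the same type as $\rho|_{G_{F_w}}$. For large $K/F_w$, there is a $\Lambda$-valued family over a disc $|x|\le\delta$ that is congruent to $r|_{G_K}$ modulo $x\Lambda$ and lies on the component of $\mathfrak X_K$ through $b$.
\end{lem}

\begin{proof}
By \ref{finite}, the local cocycle lifts successively to finite cocycles in $1+\rad(\Lambda/x^j\Lambda)$. This gives a formal arc through $\rho$ in $\mathfrak X_K$, along which the powers of $N$ have the same ranks as at $\rho$. By Artin approximation \cite{Art}, there is a convergent arc satisfying the same upper bounds on ranks and agreeing with the formal one to high order. It is still $\Lambda$-valued and lifts $r$.

On a small disc, all of its specializations have the type of $\rho$, so they are linked to $b$ by \ref{link}. There are uncountably many of them and only countably many fields $K$. So for some $K$ infinitely many lie on the unique component through $b$, and then the whole disc does.
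\end{proof}

\subsection{Global Galois deformations}

\begin{defn}\label{good}
Let $r$ be a degeneration of $\rho$, and let $\rho'$ be balanced and pure at every finite place. The pair $(r,\rho')$ is \emph{good} if:
\begin{enumerate}
\item $\overline\rho\cong\overline\rho{}'$, and $\rho$ and $\rho'$ have the same type at every finite place;
\item $r$ is large, and regular elements are dense in $\rho'(H)$;
\item for some open subgroup $H_0\subset H$, the restriction $\rho'|_{H_0}$ is irreducible and regular elements are dense in $\rho(H_0)$.
\end{enumerate}
\end{defn}

\begin{thm}\label{path}
Let $(r,\rho')$ be good. After a harmless solvable base change there are a finite set $S$ of places of $F^+$ split in $F$, a constant $C$, and a complete local Noetherian $\cO$-domain $A$ with points $z,z':A\to\cO$, such that the following holds. Put $J=\ker z\cap\ker z'$ and $A_N=A/p^NJ$. For each $N$ there are a set $Q$ of at most $C$ places $v\notin S$, split in $F$ and with $q_v\equiv1\bmod p^N$, and a conjugate self-dual representation
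\[ y_N:\Gal(F(S\cup Q)/F)\to\GL_n(A_N) \]
with these properties.
\begin{enumerate}
\item It specializes to $\rho$ at $z$ and to $\rho'$ at $z'$.
\item At each place above $p$ it is the reduction of a representation over $A$ whose characteristic zero specializations are semistable with the weights of $\rho$.
\item At a chosen place of $F$ above $v\in Q$ it is tame. A Frobenius lift and a generator of tame inertia act by the reductions of $\Phi_v\in\GL_n(A)$ and $1+(\chi_v-1)e_v$, where $\chi_v\in1+pJ$ and $e_v\in\mathrm M_n(A[1/p])$ is an idempotent commuting with $\Phi_v$. The characteristic polynomials $P_{v,1},P_{v,2}\in A[X]$ of $\Phi_v$ on the image and kernel of $e_v$ have resultant dividing $p^C$ at $z$ and at $z'$.
\end{enumerate}
The set $S$ may be required to contain the places above any given finite set.
\end{thm}

\begin{lem}\label{embed}
Let $\widetilde G\to G$ be a surjection of compact $p$-adic Lie groups whose kernel is a finite $p$-group. After a harmless solvable base change, a surjection $G_{F^+}\to G$ that is unramified almost everywhere lifts to such a surjection onto $\widetilde G$.
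\end{lem}

\begin{proof}
By induction, assume that the kernel $W$ is abelian and killed by $p$. After a base change, the obstruction in $H^2(F^+,W)$ is everywhere locally trivial. The group of such classes is dual to the group of locally trivial classes in $H^1(F^+,W^\vee(1))$, and these are inflated from the splitting field of $W^\vee(1)$. For an extension of degree $p$ disjoint from that field, corestriction is therefore zero on the latter group. Dually, restriction kills the obstruction.

Surjectivity of a lift can be tested in a finite quotient of $\widetilde G$ into which $W$ injects. Choose places that split completely in the resulting finite extension and in $F^+(\zeta_p)$. Twist the lift by a cocycle whose values at their Frobenius elements generate $W$, which exists by \cite[(9.2.3)]{NSW}.
\end{proof}

\begin{proof}[Proof of \ref{path}]
\emph{Step 1: interpolation on generators.} We can choose self-dual lattices for $\rho'$, and blockwise for $\rho$, whose reductions are semisimple. Indeed, start from \cite[Lemma 2.1.5]{CHT}, and split off isotropic submodules of the reduction by conjugating by a cocharacter evaluated at a root of $\varpi$. Over $\overline\F_p$, a semisimple module determines its polarization up to isomorphism. So we may assume that $\rho$ and $\rho'$ are congruent as homomorphisms on $G_{F^+}$. Rescale $x$ and ramify $E$. We then have $\cG$-valued homomorphisms $r$ over $\cO[x]/(x)$ and $r'$ over $\cO[x]/(x-\varpi)$, the second extending $\rho'$, whose coordinates agree modulo $\varpi^2$.

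Let $G$ be the image of $(r,r',\epsilon)$. Choose finitely many topological generators $g_i$ of $G$ that include:
\begin{itemize}
\item an element $g_0\in\ker r\cap\ker r'$ with $\epsilon(g_0)\ne1$ (see \ref{cyc});
\item elements $h\in H$ with $r(h)$ semisimple and $\rho'(h)$ regular, such that the $r(h)$ span $\Lambda_0$;
\item elements $h\in H_0$ with $\rho(h)$ and $\rho'(h)$ regular, such that the $\rho'(h)$ span $\mathrm M_n(E)$.
\end{itemize}
Interpolating coordinates linearly gives $\gamma_i\in\cG(\cO[[x]])$, with values $r(g_i)$ at $x=0$ and $r'(g_i)$ at $x=\varpi$.

\emph{Step 2: the ring $A$.} Let $S$ contain the places above $p$ and those where $(r,r')$ ramifies. For $v\in S$, let $Z_v\subset\mathfrak X_{K_v}$ be the component through $\rho'$ that contains the arc of \ref{arc}. Consider the irreducible space $\prod_vZ_v\times\{0<|x|<1\}$. On it, the $\Lambda$-coordinates of finitely many generators of the universal local images are functions. Take the Zariski closure of their graph over $\prod Z_v\times\{|x|<1\}$. It is irreducible and carries $\Lambda$-valued local families $\varrho_v$. It has a point $z'$ given by $\rho'$ and $x=\varpi$. It also has a point $z$, the limit of the arcs at $x=0$, where $\varrho_v$ specializes to $r|_{G_{K_v}}$.

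Pass to a finite normal irreducible cover on which the characteristic polynomials of the $\gamma_i\in\Lambda^\times$ split, and lift $z$ and $z'$. For each $h=g_i$ listed above and each eigenvalue of $\rho(h)$, collect the roots that specialize to this eigenvalue at $z$. This factors the characteristic polynomial of $\gamma_i$, with nonzero resultant at $z$ and $z'$. Invert the resultants. We obtain spectral idempotents, and by repeating generators we may assume there is one, $e_i$, for each listed $h=g_i$. The $e_i$ span the fibres of $\Lambda$ at $z$ and $z'$, so they span everywhere after one more function is inverted.

The resulting space is connected, normal, and finite over a product of open discs and affine lines. So $z$ and $z'$ lie in one connected component of the preimage of some relatively compact open polydisc. They then lie in one formal fibre of the preimage $Y$ of the corresponding closed polydisc. Let $A$ be the completion of $\cO(Y)^\circ$ along this fibre. By excellence, $A$ is a normal local domain. A power of $x$ lies in $pA$, and for each $m$ the family $\varrho_v$ is trivial modulo $p^m\Lambda_A$ on an open subgroup.

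Choose $a\ge1$ so that $\tilde e_i=p^ae_i$ and $\tilde f_i=p^a(1-e_i)$ lie in $\Lambda_A$. Choose $b$ so that $\epsilon(g_0)-1$ divides $p^b$ and
\begin{equation}\label{consts}
p^b\Lambda_A\subset\sum_iA\tilde e_i,\qquad p^b\Lambda_A\subset\{\tilde e_iZ\tilde e_i+\tilde f_iZ\tilde f_i:Z\in\Lambda_A\}+(\mathrm{Ad}\gamma_i-1)\Lambda_A.
\end{equation}
Fix $k$ much larger than $a$, $b$ and the valuations of the resultants at $z$ and $z'$. Then fix $m_0$ much larger than $k$.

\emph{Step 3: an approximate family.} Let $\widetilde G\subset\cG(A_{m_0})\times\Z_p^\times$ be the closed subgroup generated by the $(\gamma_i,\epsilon(g_i))$. Reduction modulo $J$ maps it onto $G$. The kernel is a finite $p$-group, because $p^{m_0}J=J\cap p^{m_0}A$ and $\cO[[x]]$ has finite image in $A/p^{m_0}$. By \ref{embed}, after base change there is a homomorphism $y:G_{F^+}\to\cG(A_{m_0})$ lifting $(r,r')$ such that $(y,\epsilon)$ has image $\widetilde G$.

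Make another harmless solvable base change. It removes the finite ramification of $y$ outside $S$, splits $S$ in $F$, and makes $y$ and $\varrho_v$ trivial modulo $p^{m_0}$ at $v\in S$. Here we transport $\varrho_v$ to each new place above $v$ by conjugating by an element of $\ker(r,r')$. Now $y|_{G_v}=\varrho_v$ modulo $p^{m_0}J$.

\emph{Step 4: Taylor--Wiles places.} Let $T=\Lambda_A\otimes_AJ/p^kJ$, with the adjoint action through $y$, and let $T^*$ be its Cartier dual. Let $M$ be the field cut out by $(y\bmod p^{m_0},\epsilon)$. By class field theory, $y\bmod p^{m_0}$ and all cocycles of $\Gal(F(S)/F^+)$ in $T^*$ factor through one finite quotient $\Omega$.

For each $e_i$, choose $h_i\in H$ with $y(h_i)=\gamma_i$. For each $\tau$ in the image of $G_M$ in $\Omega$, choose a place $v$ with Frobenius $\tau h_i$ in $\Omega$ and with $q_v\equiv1\bmod p^{N+k}$. These places form $Q$. Lift the image of Frobenius under $y$ to $\Phi_v\in\Lambda_A^\times$. By Hensel's lemma there is an idempotent $e_v$ commuting with $\Phi_v$, with $\tilde e_v=p^ae_v\equiv\tilde e_i\bmod p^k$. Put $\tilde f_v=p^a-\tilde e_v$, and start with $\chi_v=1$.

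We allow three modifications of $(\Phi_v,e_v,\chi_v)$, with parameters $X,Z\in p^kJ\Lambda_A$ and $\beta\in p^kJ$:
\[ \text{conjugation by }1+X,\qquad\Phi_v\mapsto(1+\tilde e_vZ\tilde e_v+\tilde f_vZ\tilde f_v)\Phi_v,\qquad\chi_v\mapsto(1+p^a\beta)\chi_v. \]
Any triple obtained in this way defines a tame homomorphism on $G_v$ modulo $p^{N+k}J$, and satisfies (3). To first order, the modifications give a subgroup $\mathcal L_v\subset H^1(G_v,T)$. It contains $p^bH^1_{\mathrm{ur}}$ by \eqref{consts}. It also contains the classes sending a generator of inertia to $\beta\tilde e_i$, for $\beta\in J/p^kJ$.

Let $H^2_c(T)$ denote cohomology of $\Gal(F(S\cup Q)/F^+)$ with compact support. We claim that
\begin{equation}\label{kill}
p^{3b}H^2_c(T)\subset\mathrm{image}\Big(\bigoplus_{v\in Q}\mathcal L_v\to H^2_c(T)\Big).
\end{equation}
By Poitou--Tate duality, we must show that $p^{3b}$ kills any $\xi\in H^1(F(S\cup Q)/F^+,T^*)$ orthogonal to all the $\mathcal L_v$. The class $\xi'=p^b\xi$ is unramified at $Q$, and $\xi'(\tau h_i)$ annihilates every $\beta\tilde e_i$. Subtracting the case $\tau=1$, we see that $\xi'(\tau)$ annihilates these elements for every $\tau\in G_M$. By \eqref{consts}, $p^b\xi'$ is inflated from $\Gal(M/F^+)$. The element $(\gamma_0,\epsilon(g_0))=(1,\epsilon(g_0))$ is central in this group and acts on $T^*$ by $\epsilon(g_0)$. Hence $p^b$ kills its cohomology, which proves \eqref{kill}.

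\emph{Step 5: successive approximation.} Let $m_0\le m\le N$. Suppose we have a homomorphism $\Gal(F(S\cup Q)/F^+)\to\cG(A_m)$ congruent to $y$ modulo $p^kJ$. Suppose it is locally given by conjugates of the $\varrho_v$ at $S$, and by triples as above at $Q$. The obstruction to lifting it to $A_{m+k}$, with these same local homomorphisms up to conjugacy, is a class $o\in H^2_c(T)$.

Reduce to $A_{m+k-3b}$, and enlarge the coefficient module to $\Lambda_A\otimes p^{m-3b}J/p^{m+k-3b}J\cong T$. The ideal involved has square zero, and the obstruction becomes $p^{3b}o$. By \eqref{kill}, it vanishes after modifying the triples with parameters divisible by $p^{m-3b}$. We obtain a homomorphism of the same kind over $A_{m+k-3b}$, congruent to the old one modulo $p^{m-3b}J$. Iterate until $m\ge N$, and compose with $\Lambda_A\to\mathrm M_n(A)$.
\end{proof}

\section{Automorphic theory}\label{aut}

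\subsection{Auxiliary automorphic Galois representations}

We use two results of Patrikis and Taylor \cite[Theorems 2.1 and 1.7]{PT}. An irreducible regular compatible representation becomes cuspidal after a harmless base change. The compatible system of a cuspidal representation has an irreducible member.

\begin{lem}\label{dwork}
Let $\Gamma$ be a finite quotient of $G_{F^+}$ through which $\overline\epsilon$ and $\overline\eta$ factor. Let $k\ge1$ and $m=2k|\Gamma|$. After a harmless base change there is a cuspidal $D$ of dimension $m$ with these properties: $\overline D$ is the semisimplification of $\F[\Gamma]^{2k}$; the Zariski closure of its image contains $\SL_m$; and the gaps between its Hodge--Tate weights are as large as we please.
\end{lem}

\begin{proof}
The module $\F[\Gamma]^{2k}\cong\F[\Gamma]^k\oplus(\F[\Gamma]^k)^\vee\otimes\overline\epsilon^{1-m}$ is symplectic with multiplier $\overline\epsilon^{1-m}$. By \cite[Theorem 3.1.2]{BLGGT}, after a harmless base change it is the reduction of the representation attached to an ordinary polarized cuspidal automorphic representation of weight zero. The proof there uses a fibre of the Dwork family with maximally unipotent reduction above $p$, so this automorphic representation is a twist of Steinberg above $p$. Its Galois representation is therefore strongly irreducible. Twisting by a character of $p$-power order makes it self-dual.

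After solvable base change, descend it to a definite unitary group. The big ordinary Hecke algebra is finite and torsion-free over the weight algebra, and its points of dominant algebraic weight are classical \cite[\S2]{Ger}. So our representation is a $p$-adic limit of automorphic ones of weights $j!\lambda$, for any dominant $\lambda$. Those close to the limit are strongly irreducible, hence cuspidal. Indeed, in regular weight this is tested on the finitely many subgroups of index at most $m$ with the given ramification.

Choose $\lambda$ so that the differences of distinct Hodge--Tate weights are pairwise distinct. The Lie algebra of the Zariski closure is normalized by a Hodge--Tate cocharacter, so it is spanned by root spaces and diagonal matrices. Being irreducible, it contains $\mathfrak{sl}_m$. The twist by $\eta^{m-1}$ does not change the reduction.
\end{proof}

The next lemma is a variant of the change of type argument of \cite{SW}.

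\begin{lem}\label{hilb}
Let $L^+$ be totally real and $\kappa\ge1$. Let $T$ be a finite set of finite places, one of which splits completely in $L^+(\zeta_p)$. There is a Hilbert eigenform $f$ of parallel weight $2\kappa+2$ and trivial central character, with $\overline\rho_f=1\oplus\overline\epsilon^{-1}$, that is a twist of Steinberg at $T$, supercuspidal at the other places above $p$, and unramified or supercuspidal elsewhere.
\end{lem}

\begin{proof}
Let $B$ be the definite quaternion algebra ramified at $T$ and above $p$, and also, if parity requires it, at one more place $u$ with $q_u\equiv-1\bmod p$. The field $L^+(\zeta_p)$ does not embed in $B$, so $B^\times/L^{+\times}$ has no element of order $p$. Hence automorphic forms of maximal level and trivial central character are an exact functor of the coefficients.

As coefficients, take the tensor product of the following: the representations $\Sym^{2\kappa}\otimes\det^{-\kappa}$; a character of $\cO_{B_u}^\times$ of order $p$; and, at each $w|p$ outside $T$, the representation induced from a nontrivial smooth character of the pro-$p$ Sylow subgroup of $\cO_{B_w}^\times/\cO_{L^+_w}^\times$. The reduction has a trivial constituent, so the eigenvalues of the constant function lift to characteristic zero. Apply the Jacquet--Langlands correspondence.
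\end{proof}

\begin{prop}\label{aux}
Let $\rho$ be balanced, and let $\phi$ be a $p$-adic representation of $G_F$ through which $\rho$ and $\epsilon$ factor. After a harmless base change there are a compatible $\Theta$ and a cuspidal $\rho'$ such that:
\begin{enumerate}
\item $\rho\otimes\Theta$ and $\rho'$ have the same reduction and the same types, and the gaps between the Hodge--Tate weights of $\Theta$ exceed any bound given in advance;
\item $\Theta$ and $\rho'$ are irreducible on $\ker\phi$;
\item if $\Psi$ is $\Theta$ or $\rho'$, if $g\in G_F$, and if $\alpha$ is an invertible matrix with $\alpha^{\dim\Psi}$ regular, then $\alpha\otimes\Psi(gh)$ is regular for a dense set of $h\in\ker\phi$.
\end{enumerate}
Consequently, if $r$ is a large degeneration of $\rho$ and $r|_{G_F}$ factors through $\phi$, then $(r\otimes\Theta,\rho')$ is good.
\end{prop}

\begin{proof}
Choose $\Gamma$ as in \ref{dwork}, such that $\overline\rho$ factors through it and $|\Gamma|>\dim\phi(G_F)+1$. Let $D_1$ and $D_2$ be given by \ref{dwork} for $k=1$ and $k=n$. Then $P=\rho\otimes D_1$ and $P'=D_2$ have the same dimension $m$ and the same reduction. We now correct their types.

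Let $S$ contain the places above $p$ and all places where something constructed so far ramifies. After base change, $S$ splits in $F$, and the conclusion of \ref{slopes} holds for $P$ and $P'$ at a chosen place above each $v|p$. Let $L^+/F^+$ be totally real and cyclic of degree $m$, split at $S$, and totally ramified at some other place. Put $L=L^+F$.

For $v\in S$, match the $m$ places of $L^+$ above $v$ with a Jordan basis for the monodromy operator of $P$ at $v$. For $2\le k\le m$, let $T_k$ consist of the places matched with blocks of size $k$, together with one extra place $u_k$. The $u_k$ lie above distinct places outside $S$ that split completely in $L(\zeta_p)$. Define $T_k'$ from $P'$ in the same way, with the same $u_k$. Let $f_k$ and $f'_k$ be given by \ref{hilb} for $T_k$ and $T_k'$, with a common $\kappa_k$.

Choose a de Rham character $\psi$ of $G_L$ with $\psi\psi^c=1$, whose weights at the $j$th place above $v|p$ are the numbers $h_{\tau,j}$ of \ref{slopes} for $P$. Dividing by a Teichm\"uller lift, assume $\overline\psi=1$. Define $\psi'$ from $P'$ likewise. Put
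\[ X=\Ind_L^F\Big(\psi\otimes\bigotimes_{k=2}^m\Sym^{k-1}(\rho_{f_k}\otimes\eta)\Big), \]
and define $X'$ from $\psi'$ and the $f_k'$. Finally put $\Theta=D_1\otimes X'$ and $\rho'=D_2\otimes X$.

These representations are compatible, and $\overline X\cong\overline X{}'$. At $v\in S$, the representations $X$ and $X'$ have the types of $P\otimes W$ and $P'\otimes W$. Here $W$ stands for one type of dimension $m!$, with $N=0$ and, if $v|p$, a single slope. Outside $S$, the types of $X$ and $X'$ agree. So $P\otimes X'$ and $P'\otimes X$ have the same types everywhere. Taking the weights of $D_1,D_2,f_2,\dots,f_m$ on rapidly increasing scales makes them regular and gives (1).

Fix $\Psi$, and let $\mathbf K$ be the Zariski closure of the joint image of $G_L\cap\ker\phi$ on the factors of $\Psi$ and their $\Gal(L/F)$-conjugates. An open subgroup of inertia at a conjugate of $u_k$ acts by nontrivial unipotent elements on exactly one two-dimensional factor, and trivially on all the others. So $\mathbf K$ contains $\SL_2$ in each such factor separately. It also contains $\SL(D_i)$: its image there is normal, and it is not central because $\dim\phi(G_F)$ is too small. Moreover $\ker\phi$ surjects onto $\Gal(L/F)$. This proves (2), and so $\rho'$ is cuspidal after a harmless base change.

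For (3), let $g$ have order $e$ in $\Gal(L/F)$. The eigenvalues of $\alpha\otimes\Psi(g)$ are the $e$th roots of the eigenvalues of its $e$th power on one summand in each cycle. By multiplying by elements of $\mathbf K$, we can vary $D_i(g)$, and the action of $g^e$ on each two-dimensional factor in each cycle, independently in cosets of special linear groups. For generic choices the eigenvalues are distinct. This applies to every connected component, so (3) follows.

For the last assertion, $r\otimes\Theta$ is large by (2) and (3). Take $H_0$ to be the preimage in $H$ of the identity component of the Zariski closure of $\rho(H)$. The remaining conditions of \ref{good} follow from (1)--(3).
\end{proof}

\subsection{Unitary groups}

In this subsection, assume that $F/F^+$ is unramified at all finite places and split above $p$, that $[F^+:\Q]\ge3$, and that $\eta$ is crystalline above $p$ and unramified elsewhere. For $n\ge2$, there is an $n$-dimensional Hermitian space with a self-dual lattice, of signature $(n-1,1)$ at two real places and definite at the others. Let $G$ be its unitary group. The associated locally symmetric spaces are compact, with even middle degree $\delta=2(n-1)$. We take levels $U$ that are hyperspecial at inert places, and coefficients in a lattice in an algebraic representation.

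\subsubsection{}\label{endo}
We need the following consequences of the endoscopic classification (\cite{Mok}, \cite[Theorem 1.7.1]{KMSW}, \cite{CZ}).
\begin{enumerate}
\item The rational cohomology decomposes according to parameters $\psi=\boxplus_{i=1}^t\Pi_i[b_i]$. Each has a semisimple conjugate self-dual Galois representation $\rho_\psi$, normalized using $\eta$. If $\rho_\psi$ is irreducible, then $t=b_1=1$. If it is balanced, then all $b_i=1$.
\item If all $b_i=1$, the $\psi$-part lies in degree $\delta$. As a module for the Hecke algebras at split places, it is a sum of $m(\psi)$ copies of $\bigotimes_v(\boxplus_i\Pi_{i,v})^{U_v}$.
\item A conjugate self-dual cuspidal $\Pi$ of the given weight, unramified at inert places, has $m(\Pi)=n^2$. If all $b_i=1$ and $t\geq2$, then $m(\psi)<n^2$.
\end{enumerate}
To see (3), note that the packet on $U(n-1,1)$ consists of $n$ discrete series, each contributing one dimension. They are indexed by the Hodge--Tate weights. The member indexed by a weight of $\Pi_i$ corresponds to a fixed character of $\{\pm1\}^t$ times the $i$th projection. At all other places the relevant member of the packet is unique. So the multiplicity formula admits all $n^2$ choices when $t=1$, and excludes some when $t\ge2$.

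\subsubsection{}\label{hecke}
We recall the level structure of \cite[\S\S2--3]{Tho} at a split place $v$ with $q_v\equiv1\bmod p^N$. Let $U_{0,v}$ be the parahoric subgroup of type $(n_1,n_2)$. Let $\Delta_v$ be the maximal $p$-quotient of $k(v)^\times$, and let $U_{1,v}$ be the kernel of the map $U_{0,v}\to\Delta_v$ given by the determinant of the first block. There are monic polynomials $P_{v,1},P_{v,2}$ whose coefficients are commuting Hecke operators at level $U_{1,v}$. On the Jacquet module they are the Hecke polynomials of the two factors of the Levi subgroup, which we normalize using $\eta$. Put
\[ \kappa_v=\big(\Res(P_{v,1}(q_vX),P_{v,2}(X))\,\Res(P_{v,1}(X),P_{v,2}(q_vX))\big)^{2^n}. \]

Let $\pi_v$ be irreducible, and consider the part of $\pi_v^{U_{1,v}}$ on which $\Delta_v$ acts by a given character. It has dimension at most $2^n$. If it is nonzero, the geometric lemma, applied to the standard module of $\pi_v$, leaves two possibilities. Either the character is trivial, the monodromy is nonzero, and $\kappa_v$ acts as zero; or the monodromy is zero, and inertia acts by the character on $n_1$ dimensions and trivially on the other $n_2$. Hence, for a Frobenius lift $\phi_v$ and $\sigma\in I_v$, the following hold in the associated Galois representation:
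\begin{equation}\label{rel}
P_{v,1}P_{v,2}=\det(X-\phi_v),\qquad\kappa_v(\sigma-1)P_{v,1}(\phi_v)=0,\qquad\kappa_v(\sigma-\langle\sigma\rangle)P_{v,2}(\phi_v)=0.
\end{equation}

Finally, let $\iota$ and $\mathrm{Tr}$ be the inclusion and trace between hyperspecial level and level $U_{0,v}$. There are polynomials $z_i,w_i$ in the coefficients of $P_{v,1},P_{v,2}$ such that
\begin{equation}\label{old}
\Res(P_{v,1},P_{v,2})\equiv\sum_iw_i\circ\iota\circ\mathrm{Tr}\circ z_i\pmod{p^N}
\end{equation}
in the Hecke algebra. Indeed, modulo $p^N$ the Iwahori--Hecke algebra is the group algebra of $\Z^n\rtimes S_n$. By \cite[\S2]{Tho} we can arrange that $\sum_i\sigma(z_i)w_i$ is the resultant for $\sigma\in S_{n_1}\times S_{n_2}$, and zero for all other $\sigma\in S_n$.

\begin{thm}\label{cusp}
Let $r$ be a degeneration of $\rho$, with $n\geq 2$, and let $(r,\rho')$ be good with $\rho'$ cuspidal. Then $\rho$ is cuspidal after a harmless base change.
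\end{thm}

\begin{proof}
After a solvable base change, the assumptions of this subsection hold, and $\rho$ and $\rho'$ are semistable at all finite places. Apply \ref{path}, including in $S$ a place $v_0\nmid p$ at which both are unramified. Let $U$ be hyperspecial outside $S$, a deep principal congruence subgroup at $v_0$, and Iwahori at the rest of $S$. Take the coefficients corresponding to $\rho'$.

Let $h$ and $h'$ be the dimensions of the $\rho$-part and the $\rho'$-part of the cohomology at level $U$. The dimensions of the local invariants in \ref{endo}(2) depend only on the Jordan types, which agree. Suppose that $\rho$ is not cuspidal. Then $0\le h<h'$ by \ref{endo}, and we derive a contradiction. Below, \emph{bounded} means bounded independently of $N$, for large $N$.

Take $Q$ and $y_N$ from \ref{path}, with $n_1$ equal to the rank of $e_v$ at $v\in Q$. Put $\Delta=\prod_{v\in Q}\Delta_v$, and let $\fa\subset\cO[\Delta]$ be the augmentation ideal. The elements $\chi_v$ make $A_N$ an $\cO[\Delta]$-algebra, with $\fa$ mapping into $J$. Let $C_N$ be the complex computing cohomology at level $U_1(Q)$, localized at the maximal ideal given by $\rho'$ and the factorizations at $z'$. It is a bounded complex of finite free $\cO[\Delta]$-modules, on which Hecke operators act up to homotopy. The quotient $C_N/\fa$ computes the localized cohomology at level $U_0(Q)$.

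\emph{Step 1: an approximate idempotent.} Start from the universal ring for conjugate self-dual determinants of $\Gal(F(S\cup Q)/F)$ that lift $\overline\rho$ and are semistable with weights in a fixed large interval (\cite{WWE}, \cite[\S2]{NT}). Adjoin $\Delta$ and the coefficients of the $P_{v,i}$, and complete at the ideal given by $z'$. Impose the first relation in \eqref{rel}, and the traces of the other two against all group elements. Call the result $R_N$. It maps to $A_N$ through $y_N$. It also maps to the Hecke algebra of the part of $H^*(C_N)[1/p]$ on which $\rho_\psi$ is irreducible.

We claim that the cotangent module of $R_N/\fa$ at $z'$ has bounded length. The number of generators is bounded, since $|Q|$ is \cite[\S2]{NT}. Let $\partial$ be a derivation at $z'$ with values in $E/\cO$. Modulo $\fa$, the relations give
\[ \kappa_v\Res(P_{v,1},P_{v,2})\tr(g(\sigma-1))=0\qquad(g\in G_F,\ \sigma\in I_v), \]
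and the scalar factor has bounded valuation at $z'$. By Newton's identities, a bounded multiple of $\partial$ therefore defines a determinant that is unramified at $Q$. For $Q=\emptyset$, the characteristic zero tangent space at $\rho'$ lies in $H^1_g(F(S)/F^+,\ad(\rho'))$. This group vanishes by \cite[Theorem A]{Tho} and purity, so the cotangent module for $Q=\emptyset$ is a fixed finite group. Thus a bounded multiple of $\partial$ kills the determinant. Multiplying by the resultants, it kills the $P_{v,i}$ too. This proves the claim.

Let $I$ be the kernel of $y_N:R_N\widehat\otimes_{\cO[\Delta]}A_N\to A_N$. Its Fitting ideal annihilates $I$, and specializes at $z'$ to the Fitting ideal of this cotangent module. So there is an element $e$ with $eI=0$ and with $y_N(e)(z')$ of bounded valuation.

\emph{Step 2: traces.} Choose $g_1,\dots,g_{n^2}\in G_F$ whose images under $\rho'$ form a basis of $\mathrm M_n(E)$. Put $u=\det(\tr(g_ig_j))\in R_N$. This expression vanishes on reducible representations, but not on $\rho'$. By Chebotarev, some Hecke operator $\tilde u$ acts by it on all of $H^*(C_N)[1/p]$. Supertraces over $\cO[\Delta]$ can be computed after inverting $p$. So $\tau(T)=\str(\tilde uT\mid C_N)$ is a well-defined $\cO[\Delta]$-linear form on $R_N$, which we extend $A_N$-linearly. It satisfies $\tau(eT)=y_N(T)\tau(e)$.

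Put $\alpha=y_N(ue)$ and $\beta=\tau(e)$. At $z'$, the element $e$ kills every generalized eigenspace except that of $\rho'$ with the chosen factorizations. This one has dimension $h'$, because the factors are coprime. So $\beta(z')=h'\alpha(z')$. As $h<h'$, the element
\[ b_N=\prod_{j=0}^h(\beta-j\alpha)\in A_N \]
has bounded valuation at $z'$.

\emph{Step 3: an operator of rank $h$.} Choose a spherical Hecke operator $f_0$, independent of $N$, that is nonzero at $\rho$ and kills all other eigensystems of level $U$. After multiplying it by a power of $p$, its action on the complex of level $U$ factors through $\cO^h[-\delta]$. By \eqref{old}, the operator $f_1=f_0\prod_v\Res(P_{v,1},P_{v,2})$ at level $U_0(Q)$ is congruent modulo $p^N$ to a composite $\lambda\circ\nu$ through a finite free module in degree $\delta$. Rationally, the image of $\lambda$ lies in the $\rho$-part.

Let $P^0_{v,2}$ be the second factor at $z$, and put $f_2=\prod_v\Res(P_{v,1},P_{v,2}^0)^{2^n}$. On the $\rho$-part, $f_2$ kills all factorizations except the one at $z$. So $\nu f_2\lambda$ has rank at most $h$. Put $f=f_1f_2f_1$ and $\mathfrak c=(\fa,p^N)$. Then $f$ acts on $C_N/\mathfrak c$, up to homotopy, through a free module of rank $h$ in degree $\delta$. Moreover $\gamma_N=y_N(f)$ has bounded valuation at $z$.

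\emph{Step 4: conclusion.} Let $\mathrm{Alt}=\sum_w\mathrm{sgn}(w)w$ act on $C_N^{\otimes(h+1)}$. Since $\delta$ is even, Step 3 shows that $\mathrm{Alt}\circ f^{\otimes(h+1)}$ is homotopic to a map with entries in $\mathfrak c$. Taking $k$th powers, $(h+1)!^{k-1}\mathrm{Alt}\circ(f^k)^{\otimes(h+1)}$ is homotopic to a map with entries in $\mathfrak c^k$.

Represent $e$ by a Hecke operator $\tilde e$ with coefficients in $A_N$, and put $T=\tilde u\tilde ef^k$. By Step 2, $\str(T^i)=\beta\alpha^{i-1}\gamma_N^{ki}$. Hence
\[ \str(\mathrm{Alt}\circ T^{\otimes(h+1)})=\sum_w\mathrm{sgn}(w)\prod_{\text{cycles }o\text{ of }w}\str(T^{|o|})=\gamma_N^{k(h+1)}b_N. \]
With $\fp=\ker z$, we conclude that $((h+1)!\,\gamma_N^{h+1})^kb_N\in(\fp^k,p^N)$ for all $k$.

Lift $b_N$ and $\gamma_N$ to the compact ring $A$, and pass to limits $b$ and $\gamma$ along a subsequence. Then $b(z')\ne0$, $\gamma(z)\ne0$, and $((h+1)!\,\gamma^{h+1})^kb\in\fp^k$ for all $k$. By Krull's intersection theorem, $b$ is zero in $A_\fp$. Since $A$ is a domain, $b=0$, a contradiction.
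\end{proof}

\begin{cor}\label{tensor}
If $\rho$ has a large degeneration that factors through $\phi$ on $G_F$, then with $\Theta$ as in \ref{aux}, the representation $\rho\otimes\Theta$ is cuspidal after a harmless base change.\qed
\end{cor}

\section{The main theorems}\label{mainsec}

\subsection{The main theorem}

\begin{thm}\label{main}
If $\rho$ is balanced, then $\sigma\cong\sigma^*$ for each constituent $\sigma$, and $H^1_g(F(S)/F^+,\ad(\rho))=0$.
\end{thm}

Both assertions can be checked over a CM extension, over which $\rho$ stays balanced. So assume that each constituent is irreducible over every CM extension. By \ref{cyc}, each constituent is then irreducible on $H$. Assume also that $d=[F^+:\Q]\ge2$.

\subsubsection{}\label{span}
Let $r$ be a degeneration of $\bigoplus\rho_i$. Let $H'\subset H$ be open, and normal in $G_F$, with all $\rho_i|_{H'}$ irreducible. Suppose that $r$ gives a nonzero class in $H^1(F,\Hom(\rho_j,\rho_i))$ for each block of $\rad\Lambda_0/(\rad\Lambda_0)^2$. Then $r(H')$ spans $\Lambda_0$. Indeed, the classes remain nonzero on $H'$ by inflation-restriction, and the blocks are pairwise non-isomorphic simple bimodules over $\prod\End(V_i)$. So the algebra spanned by $r(H')$ surjects onto $\Lambda_0/(\rad\Lambda_0)^2$, and hence is all of $\Lambda_0$.

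\subsubsection{}\label{euler}
For a de Rham $G_{F^+}$-module $W$ such that $W$ and $W^\vee(1)$ have no invariants, Poitou--Tate duality gives
\[ \dim H^1_f(F^+,W)-\dim H^1_f(F^+,W^\vee(1))=e(W):=\sum_\tau\#\{\text{negative }\tau\text{-weights}\}-\sum_{v|\infty}\dim W^{c_v}. \]
Let $\sigma\oplus\sigma^*$ be regular, with $\sigma$ irreducible of dimension $m$. Let $\fg_2=\Hom(\sigma^*,\sigma)$ and $\fg_{-2}=\Hom(\sigma,\sigma^*)$, viewed as summands of its adjoint representation, and put $e_j=e(\fg_j)$. Each $c_v$ fixes a subspace of dimension $m(m-1)/2$ in $\fg_{\pm2}$. The two sets of Hodge--Tate weights are nonzero and opposite. Hence
\[ e_2+e_{-2}=md. \]

\begin{prop}\label{pol}
Every constituent $\sigma$ of $\rho$ satisfies $\sigma\cong\sigma^*$.
\end{prop}

\begin{proof}
Suppose not, so that $\sigma\oplus\sigma^*$ is balanced. Exchanging $\sigma$ and $\sigma^*$ if necessary, assume $e_{-2}>0$.

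\emph{Step 1: a third block.} Suppose $e_2\le0$. We construct an irreducible balanced $\xi$ such that $\sigma\oplus\xi\oplus\sigma^*$ is regular and
\begin{equation}\label{window}
-e_2<e_1<e_{-2}.
\end{equation}
Here $\fg_1=\Hom(\xi,\sigma)\oplus\Hom(\sigma^*,\xi)$ and $\fg_{-1}$ is the opposite summand, so that $e_{-1}=-e_1$.

Extend each embedding $\tau$ of $F^+$ to $F$, and let $A_\tau$ and $B_\tau$ be the weights of $\sigma$ and $\sigma^*$ there. Put $g_\tau(t)=\#\{a\in A_\tau:a<t\}-\#\{b\in B_\tau:b<t\}$. Then $e_1=\sum_\tau\sum_{t\in\HT_\tau(\xi)}g_\tau(t)$. Since $\sigma$ has weight zero, $\sum_{t\in\Z}g_\tau(t)=\sum B_\tau-\sum A_\tau=0$. Also $\sum_{t\in A_\tau\cup B_\tau}g_\tau(t)=2\#\{a<b\}-m^2$. Therefore
\[ \sum_\tau\sum_{t\notin A_\tau\cup B_\tau}g_\tau(t)=md-2e_2>-e_2\ge0. \]
Add the nonzero terms one at a time, stopping when the partial sum first exceeds $-e_2$. Each term is at most $m$, so this partial sum is less than $md-e_2=e_{-2}$. Add large values of $t$, where $g_\tau=0$, until the same number of weights has been chosen for every $\tau$. Let $\xi$ be induced from a conjugate self-dual character with these weights, of a cyclic CM extension disjoint from $F(\zeta_{p^\infty})$. By regularity $\xi|_H$ is irreducible, and \eqref{window} holds.

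\emph{Step 2: degenerations.} Let $h_j=\dim H^1_f(F^+,\fg_j)$, so that $h_{-2}>0$. We construct a degeneration satisfying the hypothesis of \ref{span}, writing $m_j$ for the exponent of $\Lambda$ on $\fg_j$.

If $h_2>0$, use $\sigma\oplus\sigma^*$ with $m_{\pm2}=1$ and a nonzero class in each of $\fg_{\pm2}$.

If $h_2=0$, then $e_2\le0$, and we use $\sigma\oplus\xi\oplus\sigma^*$. In both cases below, $1+\rad\Lambda_0$ is a central extension of a vector group $W$ by a vector group $Z$. Compare a global cochain with the local lifts given by \ref{finite}. This shows that the obstruction to lifting a class in $H^1_f(F^+,W)$ to an everywhere finite cocycle is a graded quadratic map, with values in
\[ H^2_c(Z)\Big/\bigoplus_vH^1_f(F_v^+,Z)\cong H^1_f(F^+,Z^\vee(1))^\vee. \]
For $\fg_2$ this space has dimension $-e_2<e_1\le h_1$. So after enlarging $E$, there is a nonzero class $\kappa\in H^1_f(F^+,\fg_1)$ whose obstruction in $\fg_2$ vanishes.
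\begin{itemize}
\item If $h_{-1}>0$, take $(m_1,m_2,m_{-1},m_{-2})=(1,2,1,1)$, so that $Z=\fg_2$. Use $\kappa$ and any nonzero classes in $\fg_{-1}$ and $\fg_{-2}$.
\item If $h_{-1}=0$, take $(1,2,2,1)$, so that $W=\fg_1\oplus\fg_{-2}$ and $Z=\fg_2\oplus\fg_{-1}$. With $\kappa$ fixed, the obstruction in $\fg_{-1}$ is linear on $H^1_f(F^+,\fg_{-2})$. Its target has dimension $e_1<e_{-2}\le h_{-2}$, so we can use a nonzero class in its kernel.
\end{itemize}

\emph{Step 3: twisting.} Let $\chi$ be a character of $G_{F^+}$ of large $p$-power order, totally ramified at a new place that splits in $F$. Replacing $\sigma$ by $\sigma\chi^a$ does not change the $e_j$, so Step 2 applies for $a=1,2,4$. For two of these values, $a$ and $b$, it uses the same number of blocks. Write $\rho_a=\sigma\chi^a\oplus\xi\oplus\sigma^*\chi^{-a}$, allowing $\xi=0$, and let $r_a$ be its degeneration. Define $\rho_b$ and $r_b$ likewise.

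These degenerations are large. Let $\iota$ be an element of inertia at the new place on which $\chi$ has maximal order. Then $r_a(\iota)$ is semisimple with at most three eigenvalues. Take $h$ in a dense open subset of $H$ on which $\rho_a$ is semisimple. For all but at most $(\dim\rho_a)^2$ residues $j$, the blocks of $\rho_a(\iota^jh)$ have disjoint spectra, and then $r_a$ is semisimple near $\iota^jh$. Three consecutive such $j$ exist, and the corresponding matrices have $r_a(h)$ in their span. Now apply \ref{span}.

The representations $\rho_a$ and $\rho_b$ have the same reduction and the same types. So if $\phi$ contains $r_a$, $r_b$ and $\chi$, a single pair $(\Theta,\rho')$ from \ref{aux} serves for both. By \ref{cusp}, $\rho_a\otimes\Theta$ becomes cuspidal, and so its compatible system has an irreducible member. After a further harmless base change that keeps this member irreducible, $\rho_b\otimes\Theta$ is cuspidal too.

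The two compatible systems agree on $\ker\chi$. By Frobenius reciprocity at the irreducible member, they differ by a twist by some $\chi^j$. Constituents at $p$ are distinguished by their weights, and $\sigma\otimes\Theta$ is irreducible on $\ker\chi$. Hence $\chi^a=\chi^{b+j}$ and $\chi^{-a}=\chi^{-b+j}$. So $\chi^{2(a-b)}=1$, a contradiction.
\end{proof}

\begin{prop}\label{diag}
Every constituent $\sigma$ of $\rho$ is pure at all finite places and strongly irreducible, and $H^1_g(F(S)/F^+,\ad(\sigma))=0$.
\end{prop}

\begin{proof}
By \ref{pol}, $\sigma$ is balanced. By \ref{tensor}, we may assume that $R=\sigma\otimes\Theta$ is cuspidal and irreducible on $H$. The representation $\Theta$ is pure at all finite places by its construction, and $\sigma$ is a summand of $R\otimes\Theta^\vee$. So $\sigma$ is pure. In weight zero, purity implies that $H^1_f=H^1_g$. Since $\ad(\sigma)$ is a summand of $\ad(R)$, the vanishing follows from \cite[Theorem A]{Tho}.

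For strong irreducibility we adapt \cite[Lemma 1.6]{PT}. By Serre's theorem on component groups, there is a finite Galois extension $F^0/\Q$ containing $F$ over which all members $R_\lambda$ have connected monodromy. Choose a place $v$ of $F^0$ whose Frobenius eigenvalues are distinct. Choose a Galois CM field of definition $M$ that contains them \cite[Lemma 1.2]{PT}. Let $\lambda$ lie above a large prime $\ell$ whose Frobenius in $F^0M$ is a complex conjugation, and let $\mathrm{Fr}\in G_{\Q_\ell}$ be a Frobenius lift.

Let $\varsigma$ be a constituent of $R_\lambda|_{G_{F^0}}$. By purity, ${}^{\mathrm{Fr}}\varsigma^\vee$ is a constituent with the same eigenvalues at $v$, so it is $\varsigma$. For each complex conjugation $c'$ of $F^0$, there is an embedding $\tau$ with $\mathrm{Fr}\circ\tau=\tau\circ c'$. Then $\HT_\tau((\varsigma^{c'})^\vee)=\HT_\tau(\varsigma)$, and so $(\varsigma^{c'})^\vee\cong\varsigma$ by regularity. It follows that the permutation action of $G_F$ on these constituents becomes trivial over a CM field $F_1$.

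Over $F_1$, then, $R_\lambda$ is a sum of strongly irreducible representations that remain distinct on open subgroups. Its trace vanishes identically on no component of the monodromy group, so the places with Frobenius trace zero have density zero. On the other hand, $\sigma|_{G_{F_1}}$ is irreducible. If it were not strongly irreducible, then by regularity it would be induced from a proper open subgroup. By Jordan's theorem on derangements, $\tr\sigma$, and with it $\tr R$, would vanish on a nonempty open subset of $G_{F_1}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of \ref{main}]
By \ref{pol}, $\rho$ is the orthogonal sum of its constituents $\rho_i$. So
\[ \ad(\rho)=\bigoplus_i\ad(\rho_i)\oplus\bigoplus_{i<j}W_{ij},\qquad W_{ij}=\Hom(\rho_i,\rho_j)\oplus\Hom(\rho_j,\rho_i). \]
By \ref{diag}, it remains to show that $H^1_f(F^+,W_{12})=0$. A nonzero class defines a degeneration $r$ of $\rho_1\oplus\rho_2$ with $m_{12}=m_{21}=1$. Both of its components are nonzero on $G_F$, as $c$ exchanges them. Let $H'$ be the preimage in $H$ of the identity component of the monodromy group. The $\rho_i$ are irreducible on $H'$, and regular elements are dense in its image. So $r$ is large by \ref{span}.

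Apply \ref{tensor} to $\rho_1$, obtaining $\Theta_1$, and then to $\rho_2\otimes\Theta_1$, obtaining $\Theta_2$. At each stage, include in $\phi$ all representations constructed so far, and take the Hodge--Tate gaps large. Then both $\rho_i\otimes\Theta_1\otimes\Theta_2$ are compatible. Their sum is balanced, and $r\otimes\Theta_1\otimes\Theta_2$ is a large degeneration of it by \ref{aux}(2) and (3). A third application of \ref{tensor} shows that
\[ (\rho_1\otimes\Theta_1\otimes\Theta_2\otimes\Theta_3)\oplus(\rho_2\otimes\Theta_1\otimes\Theta_2\otimes\Theta_3) \]
is cuspidal over some CM field. Its compatible system is a direct sum of two compatible systems, and so has no irreducible member. This contradicts \cite[Theorem 1.7]{PT}.
\end{proof}

\subsection{The proofs of Theorems \ref{A}, \ref{B} and \ref{C}}

\subsubsection{Proof of Theorem \ref{A}}
Twist $\rho$ to be conjugate self-dual. If its constituents have equal weights, then it is balanced, and \ref{main} gives the vanishing and (1). By (1), $c$ acts by $-1$ on $\ad(\rho)^{G_F}$, so $\ad(\rho)^{G_{F^+}}=0$. For a regular polarized representation with this property, (2) and (3) follow from the vanishing of $H^1_g$ by \cite[Lemma 1.3.5]{All}. The weights are equal when $\rho$ is irreducible, and, by purity, when $\rho=\rho_{\Pi,\iota}$.

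Conversely, suppose that a constituent $\sigma$ has nonzero weight. Then $\sigma\not\cong\sigma^*$, and by \ref{euler} one of the summands $W=\fg_{\pm2}$ of $\ad(\rho)$ has $e(W)>0$. If $W^\vee(1)$ has no invariants, then $H^1_f(F^+,W)\ne0$. Otherwise $E(1)$ is a summand of $W$, and the Kummer class of $p$ is a nonzero element of $H^1_g(F(S)/F^+,E(1))$.\qed

\subsubsection{Proof of Theorem \ref{B}}
Let $L=F^+(\zeta_p)$, a CM field inside $F^+(S)$. The restriction $\rho|_{G_L}$ is polarized, and $W$ is a $G_{L^+}$-stable summand of its adjoint representation, as computed in \cite[\S3.2]{All}. Its constituents are conjugate, so they have equal weights. Apply Theorem~\ref{A} over $L$, and take invariants under $\Gal(L^+/F^+)$.\qed

\subsubsection{Proof of Theorem \ref{C}}
The representation at such a point is irreducible, polarized and regular, so its Selmer group vanishes by Theorem~\ref{A}. By \cite[Proposition 1.3.13]{All}, this vanishing implies formal smoothness of the stated dimension.\qed

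\end{document}
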